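# Minimax Prediction Without Exhaustive Search for Arbitrary Designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Estimators for low rank and sparse regression are introduced whose guarantees hold for every design. The first applies to any mean that is a polynomial of fixed degree in $D$ parameters. For every $\epsilon>0$, it attains the prediction rate $\sigma^2D/n$ in time $e^{\epsilon D}$, up to polynomial factors. It attains that rate up to a factor $D^{\epsilon}$ in subexponential time. The second applies to regression on $k$ out of $p$ covariates, with $k$ fixed. It attains the minimax rate $\sigma^2k\ln p/n$ in time of order $p^{(1+\epsilon)\lceil k/2\rceil}$, roughly the square root of the cost of best subset selection. No restricted eigenvalue or incoherence condition is used, and the size of the signal affects only the running time, through its logarithm. As illustrations we consider low rank matrices and tensors, and networks with polynomial activations.

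## 1 Introduction

The statistical theory of regression with structured coefficients is well developed (Bunea et al., 2007, Candès and Plan, 2011, Raskutti et al., 2011). With $k$ relevant covariates out of $p$, the minimax prediction error is of order $\sigma^2k\ln(p/k)/n$. For a low rank matrix with $D$ free parameters, it is of order $\sigma^2D/n$. The upper bounds need no condition on the design. They are attained by searching over all supports, or over exponentially many parameter values.

However, the estimators that are used in practice attain these rates only for well conditioned designs (Bickel et al., 2009, Koltchinskii et al., 2011). Otherwise, their error bounds grow with the condition number or with the size of the signal. Kelner et al. (2023) ask when exhaustive search can be avoided for an arbitrary design. For sparse regression they reduce the exponent of $p$ from $k$ to $k-1/2$, with a logarithmic loss. For low rank models with an arbitrary design, we know of no earlier method that improves on unrestricted least squares in subexponential time with a bound that is free of the signal size.

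In this paper we show that exhaustive search is not needed in either setting.

- For a mean that is polynomial of degree $s$ in $D$ parameters, the squared prediction error is at most of order
$$\frac{\sigma^2}{n}\,t\Big(\frac{2D}{t}\Big)^{s}\ln\frac{5D}{t}$$
in time $(5D/t)^{O(t)}$, for any $s\le t\le D$. The constant in the exponent of the search can thus be made arbitrarily small, at the price of a constant factor in the error.
- For sparse regression with fixed $k$, the minimax rate is attained with the exponent of $p$ essentially halved.
- For Gaussian covariates with any known covariance matrix, the same rates hold out of sample.

The method has two parts. We first compute a seminorm that is small on noise and controls inner products with the signals in the model. It is found by repeatedly shrinking directions that carry too much weight. We then project the residuals on a ball of this seminorm, recentre, and repeat.

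We do not obtain polynomial time. In particular, the question of Kelner et al. (2023) on the existence of dictionaries of polynomial size is not answered here. Our estimators are also improper: they predict well, but need not be sparse or of low rank.

### 1.1 Relation to Other Work

The closest work is Kelner et al. (2023). We follow them in separating a design dependent preprocessing step from a convex estimation step, and in boosting by adding the current fit to the covariates. Kelner et al. (2024) rescale the covariates under a latent variable structure. Chandrasekaran et al. (2025) allow any design, but require a random support. Here both design and support are arbitrary.

Known hardness results concern algorithms that return a sparse vector (Zhang et al., 2014, Gupte and Vaikuntanathan, 2021, Lin et al., 2026), so they do not apply to our estimators. Approximating the best subset fit itself takes time about $p^{k-1}$ with the method of Har-Peled et al. (2018).

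Our construction for polynomial models multiplies the model by all monomials of degree at most $t$. For exact equations this is the XL method of Courtois et al. (2000). Barvinok (2002) uses the dimensions of the same polynomial spaces to approximate suprema. Related matrices give subexponential algorithms for random tensors (Bhattiprolu et al., 2017, Raghavendra et al., 2017, Wein et al., 2019), where the noise is isotropic in the natural coordinates. To remove that requirement, we rescale the matrices. The rescaling is a one sided form of operator scaling (Garg et al., 2020), and is related to the balanced metrics of Donaldson (2009).

Our construction for sparse models combines meeting in the middle (Horowitz and Sahni, 1974), a regularized version of the transformation of Forster (2002), and hashing by random hyperplanes (Charikar, 2002). Changing the geometry inside each bucket is in the spirit of Andoni and Razenshteyn (2015). Splitting a Gaussian observation into independent copies is standard (Nemirovski, 2000, Leiner et al., 2025).

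### 1.2 Outline of the Paper

Section 2 defines the model. Section 3 introduces the seminorms and the refinement step. Section 4 gives the algorithms, and Section 5 states the assumptions and results. Section 6 contains illustrations and Section 7 concludes. All proofs are in the Appendix.

## 2 The Model

We observe
$$Y=\mu+\sigma\xi,\tag{1}$$
where $\mu\in\mathbb R^n$ is unknown and $\xi$ is standard Gaussian. We write $|\cdot|$ for the Euclidean norm, so that the prediction error of $\hat\mu$ is $|\hat\mu-\mu|^2/n$. The mean is approximated by a known set $\mathcal M\subset\mathbb R^n$, which need not contain it.

In a *polynomial model*, $\mathcal M$ consists of the vectors $f(\theta)$, $\theta\in[-1,1]^D$, where each coordinate $f_i$ is a polynomial. A regression with covariates $X_i$ and coefficient $g(\theta)$ has $f_i(\theta)=\langle X_i,g(\theta)\rangle$. The design is then absorbed in the coefficients of $f$.

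In a *sparse model*, $\mathcal M$ consists of vectors $X\beta$, where $X$ is an $n\times p$ matrix and $\beta$ has at most $k$ nonzero entries.

In both cases, a number $A$ bounds the size of the model. It is made precise in Section 5.2.

## 3 Adapted Seminorms

### 3.1 Preliminary Concepts

Let $m\in\mathbb R^n$ be a current fit. A seminorm $N$ on $\mathbb R^n$ is *$(K,\tau)$-adapted to $u$ at $m$* if there is a vector $v$ with $|v-u|\le\tau$ such that
$$\langle v-m,z\rangle\le K\,(|v-m|+2\tau)\,N(z)\qquad\text{for all }z\in\mathbb R^n.\tag{2}$$

A *construction with constants $(K,w)$*, where $K,w\ge1$, takes as inputs $m$, $\tau\in(0,A]$ and $\gamma\ge1$. It returns a possibly random seminorm $N$ with two properties.

1. We always have $N(z)\le|z|$ for all $z$, and $\mathbb E_\xi N(\xi)\le w+\sqrt{2\gamma}$.
2. For each fixed $u\in\mathcal M$, with probability at least $1-e^{-\gamma}$, $N$ is $(K,\tau)$-adapted to $u$ at $m$.

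The Euclidean norm gives $K=1$ and $w=\sqrt n$. Our aim is a much smaller $w$ with a seminorm that can still be evaluated.

### 3.2 Refinement of a Fit

Let $\Pi_{N,\lambda}$ be the Euclidean projection on $\{z:N(z)\le\lambda\}$. A *refinement of $m$ by $Z$ at level $\lambda$* is any vector within distance $\tau$ of
$$Z-\Pi_{N,\lambda}(Z-m).\tag{3}$$

**Lemma 1.** *Suppose that $N$ is $(K,\tau)$-adapted to $u$ at $m$, and that $N(Z-\mu)\le\lambda$. Put $b=|u-\mu|$. Then any refinement $m^+$ of $m$ by $Z$ at level $\lambda$ satisfies*
$$|m^+-\mu|\le b+\tfrac14\big(|m-\mu|-b\big)_++4K\lambda+3\tau .$$

Hence, each refinement divides the excess error by four, until the noise level is reached.

## 4 Estimation Algorithms

Let $h_t=\binom{D+t}{t}$. We identify a polynomial of degree at most $t$ with its vector of coefficients in $\mathbb R^{h_t}$. The operator norm is $\|\cdot\|$.

**Algorithm 1. Seminorm for a Polynomial Model of Degree $s$.**

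Given $m,\tau$ and an integer $t\ge1$, set $h=h_t$, $\bar h=h_{t+s}$, $\bar A=A+|m|$, and
$$\epsilon_0=\frac{\tau}{s2^s\bar A},\qquad \Lambda=2\ln\Big[2\Big(\frac{\bar A}{\tau}\Big)^2\bar h\,4^{t+s}\Big(\frac{33}{\epsilon_0}\Big)^{4t}\Big],\qquad\delta=\frac{\bar A^2}{e^\Lambda-1}.$$
Let $T_i$ be the $\bar h\times h$ matrix of multiplication by the polynomial $f_i-m_i$. Start from $R=I_h$.

1. Compute $\Omega=\delta I+\sum_iT_iRR^\top T_i^\top$ and $M_i=\Omega^{-1/2}T_iR$.
2. If $\sum_iM_i^\top M_i$ has a unit eigenvector $x$ with eigenvalue above $3\bar h/h$, replace $R$ by $R(I-xx^\top/2)^{1/2}$ and go to Step 1.
3. Return $N(z)=\|\sum_iz_iM_i\|$.

For the sparse model, fix $\epsilon\in(0,1]$ and set
$$q=\lceil k/2\rceil,\quad r=q+1,\quad\kappa=20/\epsilon,\quad B=(3\kappa)^{\kappa r},\quad L=64rB,\quad\Gamma=(A+|m|)^2/\tau^2.\tag{4}$$
For a set $S$ of $q$ column indices, let $E_S$ be the span of $m$ and those columns of $X$. Let the columns of $U_S$ be an orthonormal basis of $E_S$. A *list* $\mathcal L$ is a nonempty family of such sets, and $\operatorname{avg}$ denotes the average over $S\in\mathcal L$.

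**Algorithm 2. Rescaling of a List.**

Set $\eta=1/(16B)$ and start from $Q=I_n$.

1. Compute $G=Q^{-1}$, $H_S=G^{1/2}U_S$ and $P_S=H_S(\Gamma^{-1}I+H_S^\top H_S)^{-1}H_S^\top$.
2. If $\operatorname{avg}P_S$ has a unit eigenvector $x$ with eigenvalue above $\eta$, replace $Q$ by $Q^{1/2}(I+xx^\top)Q^{1/2}$ and go to Step 1.
3. If $\operatorname{tr}(I-G)>L$, replace $Q$ by $(Q+I)/2$ and go to Step 1.
4. Return $G$. For each $S\in\mathcal L$, also return the span $V_S$ of the left singular vectors of $H_S$ whose singular values are at least $\Gamma^{-1/2}$.

**Algorithm 3. Seminorm for a Sparse Model.**

Grow a tree of lists whose root is the list of all $n_0=\binom pq$ sets. At a node with list $\mathcal L$, do the following.

1. Run Algorithm 2. Record $I-G$ and, for each $S\in\mathcal L$, the orthogonal projection on $GE_S$.
2. For each $S\in\mathcal L$, take a $1/\kappa$-net of the unit sphere of $V_S$ with at most $(3\kappa)^r$ points. The net is empty if $V_S=\{0\}$.
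3. Draw $\lceil4\ln B\rceil$ independent standard Gaussian vectors. Label each net point by the signs of its inner products with them.
4. For each label that occurs, collect the sets $S$ having a net point with that label. Make this collection a child of the node if its size is at most $|\mathcal L|/B$.

Grow $\lceil\gamma n_0^{9/\kappa}\rceil$ independent trees. Return $N(z)=\max_W|Wz|$, where $W$ ranges over all recorded matrices.

**Algorithm 4. Estimation of the Mean.**

Take a construction with constants $(K,w)$, and $\gamma\ge1$. Set $\tau=\sigma$ and $J=\lceil\log_2(2A/\sigma)\rceil$. Set $\pi_l=2^{-l}$ for $1\le l\le J$, and $\pi_0=2^{-J}$. Draw independent standard Gaussian vectors $g_0,\dots,g_J$, and define
$$Y_l=Y+\sigma\Big(\pi_l^{-1/2}g_l-\sum_{j=0}^J\pi_j^{1/2}g_j\Big).$$
Start from $m_J=0$. For $l=J,J-1,\dots,1$:

1. Run the construction with inputs $m_l,\tau,\gamma+l$, and put $w_l=w+2\sqrt{2(\gamma+l)}$.
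2. Let $m_{l-1}$ be a refinement of $m_l$ by $Y_l$ at level $\lambda_l=\sigma2^{l/2}w_l$.

Return $\hat\mu=m_0$.

## 5 Analysis of the Algorithms

### 5.1 Additional Notation

The letter $C$ denotes absolute constants, which may change from line to line. For a polynomial, $\|\cdot\|_1$ is the sum of the absolute values of its coefficients.

We count elementary operations on real numbers, and charge $h^3$ operations for an eigendecomposition of order $h$. Counts are in expectation over the random draws of the estimator. The symbol $\mathrm{poly}$ stands for a fixed polynomial in $n$, $\gamma$ and $\ln(2+(A+|Y|)/\sigma)$.

### 5.2 Assumptions

**Assumption 1 (Noise).** Model (1) holds with known $\sigma>0$, and $A\ge\sigma$ is known.

**Assumption 2 (Polynomial model).** $\mathcal M=f([-1,1]^D)$, where the $f_i$ are known polynomials of degree at most $s$, $s\geq 1$, and $\sum_i\|f_i\|_1^2\le A^2$.

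**Assumption 3 (Sparse model).** $\mathcal M$ is the set of $X\beta$ such that $\beta$ has at most $k$ nonzero entries and $\sum_j|\beta_j||X_{\cdot j}|\le A$. Here $1\le k\le p$ and $p\ge2$.

### 5.3 Remarks on the Assumptions

**Assumption 1.** We use Gaussian noise with known variance to split $Y$ into independent copies. No assumption is made on $\mu$.

**Assumption 2.** The coefficients of $f$ are arbitrary. If the parameters range over $[-a,a]^D$ with $a\geq1$, rescaling them multiplies $A$ by at most $a^s$. The error bounds do not involve $A$, so a very crude bound is enough.

**Assumption 3.** The columns of $X$ may be arbitrarily close to collinear, or exactly so. Under either Assumption 2 or 3, $\mathcal M$ is compact and its elements have norm at most $A$.

### 5.4 Polynomial Models

**Proposition 1.** *Under Assumption 2, Algorithm 1 stops after at most $h\Lambda$ updates. It is a construction with $K=1$ and $w^2=6(\bar h/h)\ln(2\bar h)$.*

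**Theorem 1.** *Suppose that Assumptions 1 and 2 hold, and let $s\le t\le D$. Run Algorithm 4 with Algorithm 1. With probability at least $1-2e^{-\gamma}$,*
$$|\hat\mu-\mu|\le\min_{u\in\mathcal M}|u-\mu|+C\sigma\sqrt{t\Big(\frac{2D}t\Big)^s\ln\frac{5D}t+\gamma}.$$
*The number of operations is at most $(5D/t)^{Ct}\,\mathrm{poly}$.*

Suppose that $\mu\in\mathcal M$, that $s$ and $\gamma$ are fixed, and that $D$ is large. For $0<c<1$, two choices of $t$ are of interest.

| Choice of $t$ | Order of $\lvert\hat\mu-\mu\rvert^2/n$ | Operations, up to $\mathrm{poly}$ |
|---|---|---|
| $\lceil cD\rceil$ | $c^{1-s}\ln(5/c)\,\sigma^2D/n$ | $\exp\{Cc\ln(5/c)D\}$ |
| $\lceil D^{1-c}\rceil$ | $\sigma^2D^{1+c(s-1)}\ln D/n$ | $\exp\{CD^{1-c}\ln D\}$ |

The rate in the first row cannot be improved over the class of polynomial models, since that class includes linear regression on $D$ covariates. The constant $c\ln(5/c)$ tends to zero with $c$. By contrast, least squares over $\mathcal M$ with $s=3$ encodes the satisfiability of a 3-CNF formula in $D$ variables. It therefore needs time $e^{c_0D}$, for a fixed $c_0>0$, under the exponential time hypothesis (Impagliazzo and Paturi, 2001).

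For rank one tensors of order $s\ge3$ with an orthonormal design, the best error at a comparable running time is conjectured to be $\sigma^2t(D/t)^{s/2}/n$, up to logarithms (Kunisky et al., 2019, Wein et al., 2019). Under that conjecture, the power $s$ in Theorem 1 is within a factor of two of the best possible. We do not close this gap.

### 5.5 Sparse Models

**Proposition 2.** *Under Assumption 3, Algorithm 3 is a construction with $K=3\kappa$ and $w=\sqrt L+C\sqrt{k\ln p}$. It records at most $4\gamma p^{(1+\epsilon)q}$ matrices.*

**Theorem 2.** *Suppose that Assumptions 1 and 3 hold, and let $\epsilon\in(0,1]$. Run Algorithm 4 with Algorithm 3. With probability at least $1-2e^{-\gamma}$,*
$$|\hat\mu-\mu|\le\min_{u\in\mathcal M}|u-\mu|+\frac{C\sigma}{\epsilon}\sqrt{k\ln p+L+\gamma},$$
*where $L\le(C/\epsilon)^{Ck/\epsilon}$. The number of operations is at most $C_{k,\epsilon}\,p^{(1+\epsilon)\lceil k/2\rceil}\,\mathrm{poly}$, where $C_{k,\epsilon}$ depends only on $k$ and $\epsilon$.*

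The term $L$ is additive and does not depend on $p$. For fixed $k$ and large $p$, the error is therefore the minimax rate times $C/\epsilon^2$.

### 5.6 Random Designs

Let $X_1,\dots,X_n$ be independent $N(0,\Sigma)$ vectors in $\mathbb R^d$, where $\Sigma$ is known and may be singular. Let the responses be $y_i=\langle X_i,\beta\rangle+\sigma\xi_i$, with independent standard Gaussian errors. Put $\mu=\Sigma^{1/2}\beta$.

Let $\Sigma^{-1/2}$ be the pseudoinverse of $\Sigma^{1/2}$. Define $\tilde X_i$ as $\Sigma^{-1/2}X_i$ plus an independent standard Gaussian vector in the kernel of $\Sigma$. Then $\tilde X_i\sim N(0,I_d)$ and $\langle X_i,\beta\rangle=\langle\tilde X_i,\mu\rangle$.

**Algorithm 5. Estimation with a Random Design.**

Set $\tau=\sigma/\sqrt n$ and $J=\lceil\log_2(2A/\tau)\rceil$. Take disjoint blocks of observations of sizes
$$n_l=\lfloor n/(2J)\rfloor+\lfloor(2/3)^ln/4\rfloor,\qquad 1\le l\le J.$$
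Run the loop of Algorithm 4 in $\mathbb R^d$ with the following change. At stage $l$, let $e$ be the vector of residuals $y_i-\langle\tilde X_i,m_l\rangle$ on block $l$. Refine $m_l$ by $Z_l=m_l+n_l^{-1}\sum_ie_i\tilde X_i$ at level $\lambda_l=|e|w_l/n_l$. Return $\hat\beta=\Sigma^{-1/2}m_0$.

**Theorem 3.** *Suppose that $\mu\in\mathcal M\subset\mathbb R^d$, where $\mathcal M$ satisfies Assumption 2 or 3, and that $0<\sigma\le A$ are known. Let $(K,w)$ be as in Proposition 1 or 2, respectively. If $n\ge CK^2J(w^2+\gamma+J)$, then with probability at least $1-Ce^{-\gamma}$,*
$$(\hat\beta-\beta)^\top\Sigma(\hat\beta-\beta)\le CK^2\sigma^2(w^2+\gamma)/n .$$

The cost of Algorithm 5 is essentially that of $J$ constructions and $J$ refinements.

## 6 Illustrations

### 6.1 Low Rank Matrices

Let $\mu_i=\langle X_i,\Theta\rangle$, where $\Theta$ is a $d_0\times d_0$ matrix of rank at most $r_0$. Writing $\Theta=UV^\top$ gives a polynomial model with $s=2$ and $D=2r_0d_0$. The matrices $X_i$ are arbitrary. Hence, this covers matrix completion with any pattern of observed entries, and phase retrieval with any measurement vectors.

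Theorem 1 gives the rate $\sigma^2r_0d_0/n$ in time $e^{\epsilon r_0d_0}\,\mathrm{poly}$ for any fixed $\epsilon>0$. This rate is minimax already for well conditioned designs (Candès and Plan, 2011).

For fixed rank, Theorem 3 shows that $d_0^{1+c}$ observations suffice, up to logarithmic factors, for every Gaussian design with known covariance. The running time is $\exp\{O(d_0^{1-c}\ln d_0)\}$. Unrestricted least squares needs $d_0^2$ observations.

### 6.2 Tensors and Polynomial Networks

A tensor of order $s$, side $d_0$ and rank $r_0$ is a polynomial of degree $s$ in $D=sr_0d_0$ parameters. Theorem 1 then applies to tensor regression and completion with no incoherence condition.

The output of a network with polynomial activations is a polynomial in its $D$ weights. Its degree depends only on the depth and on the activation. At fixed depth, the network can therefore be fitted with error $O(\sigma^2D/n)$ in time $e^{\epsilon D}\,\mathrm{poly}$ for arbitrary inputs. The size of the weights does not enter the error.

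## 7 Conclusion

We have shown that the minimax prediction rate can be reached without exhaustive search, whatever the design. For polynomial models, the exponent of the search can be reduced by any constant factor. For sparse models with fixed sparsity, it can be essentially halved.

Two questions are left open. The first is whether the power $s$ in Theorem 1 can be replaced by $s/2$. For $s=2$, this would give nearly optimal low rank regression in polynomial time for every design. The second is whether the exponent in Theorem 2 can be reduced further without losing the minimax rate.

## Appendix: Proofs

We use two standard results.

**Gaussian concentration** (Boucheron et al., 2013, Sections 2.5 and 5.4). If $F$ is 1-Lipschitz, then $\Pr(F(\xi)>\mathbb EF(\xi)+\sqrt{2\gamma})\le e^{-\gamma}$. The expected maximum of $M$ such functions exceeds the largest of their means by at most $\sqrt{2\ln M}$. In particular, the output of a construction satisfies
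$$\Pr\big(N(\xi)>w+2\sqrt{2\gamma}\big)\le e^{-\gamma}\tag{A.1}$$
when $\xi$ is independent of $N$.

**Gaussian matrix series** (Tropp, 2015, Theorem 4.1.1). For fixed $\bar h\times h$ matrices $M_i$,
$$\mathbb E\Big\|\sum_i\xi_iM_i\Big\|\le\sqrt{2\nu\ln(h+\bar h)},\qquad \nu=\max\Big\{\Big\|\sum_iM_iM_i^\top\Big\|,\Big\|\sum_iM_i^\top M_i\Big\|\Big\}.\tag{A.2}$$

### A.1 Proof of Lemma 1

Let $z=\Pi_{N,\lambda}(Z-m)$, $\tilde m=Z-z$ and $\zeta=Z-\mu$. Since $N(\zeta)\le\lambda$, the projection satisfies $\langle Z-m-z,\zeta-z\rangle\le0$. We have $\zeta-z=\tilde m-\mu$, so this reads $\langle\tilde m-m,\tilde m-\mu\rangle\le0$.

Take $v$ as in (2). Using $N(z-\zeta)\le2\lambda$,
$$\begin{aligned}|\tilde m-\mu|^2&\le\langle m-\mu,\tilde m-\mu\rangle=\langle v-m,z-\zeta\rangle+\langle v-\mu,\tilde m-\mu\rangle\\&\le2K\lambda(|v-m|+2\tau)+|v-\mu|\,|\tilde m-\mu|.\end{aligned}$$
Put $b_1=|v-\mu|$, $x=(|m-\mu|-b_1)_+$ and $\tilde x=|\tilde m-\mu|-b_1$. Since $|v-m|\le x+2b_1$, we obtain
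$$\tilde x^2+b_1\tilde x\le2K\lambda(x+2\tau)+4K\lambda b_1 .$$
If $\tilde x\ge4K\lambda$, then $\tilde x\le\sqrt{2K\lambda(x+2\tau)}\le(x+2\tau)/4+2K\lambda$. In all cases, therefore, $\tilde x\le x/4+4K\lambda+\tau/2$.

The function $a\mapsto a+(|m-\mu|-a)_+/4$ is nondecreasing and 1-Lipschitz, and $b_1\le b+\tau$. The result follows from $|m^+-\tilde m|\le\tau$. ∎

### A.2 A Lemma on Polynomials

**Lemma A.1.** *Let $\phi$ be a real polynomial of degree at most $t$ whose coefficient vector has Euclidean norm one. For every $\theta\in[-1,1]^D$ and $\epsilon_0\in(0,1]$, there is a real $\tilde\theta$ with $|\tilde\theta-\theta|_\infty\le\epsilon_0$ and $|\phi(\tilde\theta)|\ge(\epsilon_0/33)^{2t}$.*

**Proof.** By Parseval's identity, $|\phi|\ge1$ at some point of $\mathbb C^D$ whose coordinates all have modulus one. Write this point as $\theta+a+\mathrm ib$, with $a,b$ real, $|a|_\infty\le2$ and $|b|_\infty\le1$. The polynomial $\chi(x,y)=\phi(\theta+xa+yb)$ has degree at most $t$ in each variable, and $|\chi(1,\mathrm i)|\ge1$.

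Interpolate in each variable at the nodes $j\epsilon_0/(3t)$, $0\le j\le t$. At a complex number of modulus one, the sum of the moduli of the Lagrange basis polynomials is at most
$$\sum_{j=0}^t\frac{2^t(3t/\epsilon_0)^t}{j!\,(t-j)!}=\frac{(12t/\epsilon_0)^t}{t!}\le\Big(\frac{33}{\epsilon_0}\Big)^t .$$
Hence, $|\chi(x,y)|\ge(\epsilon_0/33)^{2t}$ at some pair of nodes. Take $\tilde\theta=\theta+xa+yb$. ∎

### A.3 Proof of Proposition 1

**Termination.** At every step $\sum_iM_iM_i^\top=I-\delta\Omega^{-1}\preceq I$. An update replaces $\Omega$ by
$$\Omega^{1/2}\Big(I-\tfrac12\sum_iM_ixx^\top M_i^\top\Big)\Omega^{1/2}.$$
The subtracted matrix has eigenvalues in $[0,1/2]$, and its trace exceeds $3\bar h/(2h)$. Since $\ln(1-a)\le-a$, the update lowers $\ln\det\Omega$ by at least $3\bar h/(2h)$.

Multiplication by a monomial is an isometry on coefficient vectors. Hence, $\|T_i\|\le\|f_i\|_1+|m_i|$, and initially $\Omega\preceq(\delta+\bar A^2)I=\delta e^\Lambda I$. Since $\Omega\succeq\delta I$ throughout, there are at most $2h\Lambda/3$ updates.

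Each update halves $\det(RR^\top)$. At termination we therefore have
$$\|RR^\top\|\ge\det(RR^\top)^{1/h}\ge2^{-2\Lambda/3}\ge e^{-\Lambda/2}.\tag{A.3}$$

**The size of the noise.** The bound $\sum_iM_iM_i^\top\preceq I$ and the Cauchy–Schwarz inequality give $N(z)\le|z|$. At termination, $\|\sum_iM_i^\top M_i\|\le3\bar h/h$. Then (A.2) gives $\mathbb EN(\xi)\le w$.

**Adaptation.** Let $u=f(\theta)$. Regard a top unit eigenvector of $RR^\top$ as a polynomial $\phi$, and take $\tilde\theta$ from Lemma A.1. Put $v=f(\tilde\theta)$. On $[-2,2]^D$, a monomial of degree at most $s$ is $s2^{s-1}$-Lipschitz in the maximum norm. Hence, $|v-u|\le As2^{s-1}\epsilon_0\le\tau$.

Let $a_t$ and $a_{t+s}$ be the vectors of monomials of degree at most $t$ and $t+s$, evaluated at $\tilde\theta$. By the definition of $T_i$,
$$T_i^\top a_{t+s}=(v_i-m_i)\,a_t .$$
Define $\psi=R^\top a_t$ and $\varphi=\Omega^{1/2}a_{t+s}$. Then
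$$M_i^\top\varphi=(v_i-m_i)\psi,\qquad|\varphi|^2=|v-m|^2|\psi|^2+\delta|a_{t+s}|^2 .\tag{A.4}$$

By (A.3) and Lemma A.1, $|\psi|^2\ge e^{-\Lambda/2}(\epsilon_0/33)^{4t}$. Moreover, $|a_{t+s}|^2\le\bar h4^{t+s}$ and $\delta\le2\bar A^2e^{-\Lambda}$. The definition of $\Lambda$ then gives $\delta|a_{t+s}|^2\le\tau^2|\psi|^2$. Using (A.4), for every $z$,
$$\langle v-m,z\rangle=\frac{\varphi^\top\big(\sum_iz_iM_i\big)\psi}{|\psi|^2}\le\frac{|\varphi|}{|\psi|}N(z)\le(|v-m|+\tau)N(z).$$
This is (2) with $K=1$. ∎

### A.4 A Lemma on the Rescaling of Lists

Let $\Pi_S$ be the orthogonal projection on $V_S$.

**Lemma A.2.** *Algorithm 2 stops after at most $7r\ln(1+\Gamma)/\eta$ updates. Its output satisfies*
$$0\prec G\preceq I,\qquad\operatorname{tr}(I-G)\le L,\qquad\operatorname{avg}\Pi_S\preceq I/(8B).$$
*Moreover, $|(I-\Pi_S)G^{1/2}a|\le\Gamma^{-1/2}|a|$ for all $a\in E_S$.*

**Proof.** Both updates preserve $Q\succeq I$. Define
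$$\Psi(Q)=\operatorname{avg}\ln\det\big(I+\Gamma U_S^\top Q^{-1}U_S\big)+\frac\eta2\ln\det Q .$$
This is nonnegative, and it is at most $r\ln(1+\Gamma)$ at the start.

Step 2 replaces $U_S^\top Q^{-1}U_S$ by $H_S^\top(I-xx^\top/2)H_S$. By the matrix determinant lemma, the determinant indexed by $S$ is multiplied by $1-x^\top P_Sx/2$. Also, $\det Q$ doubles. Hence, $\Psi$ falls by at least $\eta(1-\ln2)/2\ge\eta/7$.

After Step 3, the new $Q^{-1}$ is at most twice the old one. The first term of $\Psi$ thus rises by at most $r\ln2$. The change in $\ln\det Q$ is $\ln\det(I-(I-G)/2)\le-L/2$. Since $\eta L/4=r$, $\Psi$ falls by at least $r(1-\ln2)\ge\eta/7$. This proves the bound on the number of updates.

At termination, $\operatorname{avg}P_S\preceq\eta I$. The eigenvalues of $P_S$ on $V_S$ are at least $1/2$, so $\Pi_S\preceq2P_S$. The last claim holds because $(I-\Pi_S)H_S$ has operator norm at most $\Gamma^{-1/2}$. ∎

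### A.5 Proof of Proposition 2

**The size of the trees.** Sizes of lists fall by a factor of at least $B$ from parent to child. The depth is therefore at most $d_*=\ln n_0/\ln B$. The children of a node have total size at most $(3\kappa)^r=B^{1/\kappa}$ times the size of the node.

Since $1+d_*\le n_0^{1/\kappa}$, the lists of one tree have total size at most $n_0^{1+2/\kappa}$. A node records at most $2|\mathcal L|$ matrices. In total, at most
$$4\gamma n_0^{1+11/\kappa}\le4\gamma p^{(1+\epsilon)q}$$
matrices are recorded.

Each recorded $W$ has $\|W\|\le1$ and $\operatorname{tr}(W^\top W)\le L$. Hence, $N(z)\le|z|$. Gaussian concentration gives $\mathbb E_\xi N(\xi)\le\sqrt L+C\sqrt{k\ln p}+\sqrt{2\gamma}$.

**Good nodes.** Fix $u\in\mathcal M$ and put $y=u-m$. Splitting the support in two gives $y=a+b$, with $a\in E_{S_1}$, $b\in E_{S_2}$ and $|a|,|b|\le A+|m|$. At a node whose list contains $S_1$ and $S_2$, define
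$$\tilde a=\Pi_{S_1}G^{1/2}a,\qquad\tilde b=\Pi_{S_2}G^{1/2}b,\qquad\rho=|y|+2\tau .$$
By Lemma A.2 and (4), $\tilde a$ and $\tilde b$ are within $\tau$ of $G^{1/2}a$ and $G^{1/2}b$. In particular, $|\tilde a+\tilde b|\le\rho$. Call the node *good* if $|\tilde a|\le\kappa\rho$.

At a good node,
$$|Ga|+|Gb|\le|\tilde a|+|\tilde b|+2\tau\le(2\kappa+2)\rho .$$
The matrix $I-G$ and the projections on $GE_{S_1}$ and $GE_{S_2}$ are recorded. Hence,
$$\langle y,z\rangle=\langle y,(I-G)z\rangle+\langle Ga,z\rangle+\langle Gb,z\rangle\le(2\kappa+3)\rho N(z).$$
So (2) holds with $v=u$ and $K=3\kappa$ whenever some tree has a good node.

**Nodes that are not good.** Suppose that the list of a node contains $S_1$ and $S_2$, and that $|\tilde a|>\kappa\rho$. Then $\tilde a/|\tilde a|$ and $-\tilde b/|\tilde b|$ are within $2/\kappa$ of each other. So there are net points $x_1\in V_{S_1}$ and $x_2\in V_{S_2}$ with $|x_1-x_2|\le4/\kappa$. Their angle is at most $2\pi/\kappa$.

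A random hyperplane separates two unit vectors with probability equal to their angle divided by $\pi$. With $j=\lceil4\ln B\rceil$, the points $x_1$ and $x_2$ thus receive the same label with probability at least $p_1=(1-2/\kappa)^j$.

We next bound the number of sets having a net point with the label of $x_1$. By Lemma A.2 and Markov's inequality, at most $|\mathcal L|/(2B)$ sets satisfy $|\Pi_Sx_1|>1/2$.

Every net point of any other set has angle at least $\pi/3$ with $x_1$. The expected number of these other sets that share the label is at most $|\mathcal L|B^{1/\kappa}(2/3)^j$. Except with probability $p_1/2$, their number is at most
$$2|\mathcal L|B^{1/\kappa}(2/3)^j/p_1\le2|\mathcal L|B^{1/20}(3/4)^{4\ln B}\le2|\mathcal L|B^{-1.1}\le|\mathcal L|/(2B).$$
Here we used $\kappa\ge20$ and $\ln B\ge160$.

Hence, with probability at least $p_1/2$, the node has a child that contains $S_1$ and $S_2$. Moreover, $-\ln(1-2/\kappa)\le2.11/\kappa$ and $\ln B\ge8\kappa$, so that
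$$\ln(2/p_1)\le\ln2+2.11(4\ln B+1)/\kappa\le9\ln B/\kappa .$$

**Conclusion.** We claim that if a list $\mathcal L$ contains $S_1$ and $S_2$, then its subtree has a good node with probability at least $|\mathcal L|^{-9/\kappa}$. This is clear if the node itself is good. Otherwise, the previous step and induction on $|\mathcal L|$ give the lower bound
$$B^{-9/\kappa}(|\mathcal L|/B)^{-9/\kappa}=|\mathcal L|^{-9/\kappa}.$$
Applying the claim to the roots, the probability that no tree has a good node is at most $e^{-\gamma}$. ∎

### A.6 Proof of Theorems 1 and 2

**The error.** The weights $\pi_l$ sum to one. A direct computation gives $\operatorname{Cov}(Y_l,Y_j)=\sigma^2\pi_l^{-1}I$ if $l=j$, and zero otherwise. The $Y_l$ are thus independent Gaussian vectors with mean $\mu$. In particular, $Y_l$ is independent of $m_l$ and of the seminorm used at stage $l$.

Let $u\in\mathcal M$ be nearest to $\mu$, and put $b=|u-\mu|$. By the definition of a construction and (A.1), the hypotheses of Lemma 1 hold at all stages, except with probability at most $\sum_{l\ge1}2e^{-\gamma-l}\le2e^{-\gamma}$.

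On this event, $x_l=(|m_l-\mu|-b)_+$ satisfies $x_J\le|u|\le A$ and
$$x_{l-1}\le x_l/4+4K\lambda_l+3\sigma .$$
Hence,
$$x_0\le4^{-J}A+\sum_{l\ge1}4^{1-l}\big(4K\sigma2^{l/2}w_l+3\sigma\big)\le CK\sigma(w+\sqrt\gamma).$$

Proposition 2 now gives the bound in Theorem 2. For Theorem 1, use Proposition 1 and note that, when $s\le t\le D$,
$$\frac{\bar h}h=\prod_{j=1}^s\frac{D+t+j}{t+j}\le\Big(\frac{2D}t\Big)^s,\qquad\bar h\le\binom{D+2t}{2t}\le\Big(\frac{5D}t\Big)^{2t}.$$

**The number of operations.** The set $\{N\le\lambda_l\}$ contains the Euclidean ball of radius $\lambda_l\ge\tau$. A feasible point whose squared distance from $Y_l-m_l$ is within $\tau^2$ of the minimum lies within $\tau$ of the projection. The ellipsoid method (Grötschel et al., 1988) finds such a point. The number of evaluations of $N$ and of a subgradient that it needs is polynomial in $n$ and $\ln(2+|Y_l-m_l|/\tau)$.

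The projection does not increase norms, so $|m_{l-1}|\le|m_l|+2|Y_l|+\tau$. The logarithms of all quantities that occur are therefore absorbed in $\mathrm{poly}$, as is the number of stages $J$.

For Algorithm 1, each update and each evaluation of $N$ takes time polynomial in $n$ and $\bar h$. There are at most $h\Lambda$ updates.

For Algorithm 3, Lemma A.2 shows that a node costs at most $C_{k,\epsilon}|\mathcal L|\,\mathrm{poly}$ operations. The nets are images of fixed nets that depend only on $r$ and $\kappa$. An evaluation of $N$ costs $O(n^2)$ per recorded matrix. The bounds in Section A.5 on the total size of the trees complete the proof. ∎

### A.7 Proof of Theorem 3

The block sizes sum to at most $n$. They satisfy $n_l\ge n/(4J)$ and $n_l\ge(2/3)^ln/4$.

Condition on the stages before stage $l$. Put $\Delta=\mu-m_l$ and $\nu^2=|\Delta|^2+\sigma^2$. Given $e_i$, the vector $\tilde X_i$ is Gaussian with mean $e_i\Delta/\nu^2$ and covariance $I-\Delta\Delta^\top/\nu^2$. Hence,
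$$\sum_ie_i\tilde X_i=\frac{|e|^2}{\nu^2}\Delta+|e|\big(g-c\langle a,g\rangle a\big),$$
where $g$ is standard Gaussian and independent of $e$. Here $a$ is a unit vector parallel to $\Delta$, and $0\le c=1-\sigma/\nu\le|\Delta|/\nu$. We can therefore write $Z_l=\tilde\mu+|e|g/n_l$, where
$$|\tilde\mu-\mu|\le|\Delta|\left(\Big|\frac{|e|^2}{n_l\nu^2}-1\Big|+\frac{|e|\,|\langle a,g\rangle|}{n_l\nu}\right).$$

The variable $|e|^2/\nu^2$ is chi-squared with $n_l$ degrees of freedom. The condition on $n$ gives $n_l\ge CK^2w_l^2$ with $C$ large. Except with probability $Ce^{-\gamma-l}$, the following then hold:

- $|\tilde\mu-\mu|\le|\Delta|/20$ and $|e|\le2\nu\sqrt{n_l}$;
- $N(Z_l-\tilde\mu)\le\lambda_l$, by (A.1);
- $N$ is $(K,\tau)$-adapted to $\mu$ at $m_l$.

Lemma 1 is deterministic. Apply it with $\tilde\mu$ in place of $\mu$, and with $u=\mu$. This gives
$$|m_{l-1}-\mu|\le\frac38|\Delta|+\frac{8Kw_l(|\Delta|+\sigma)}{\sqrt{n_l}}+3\tau\le\frac12|\Delta|+\frac{8K\sigma w_l}{\sqrt{n_l}}+3\tau .$$
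Iterating from $|m_J-\mu|\le A$, we obtain
$$|m_0-\mu|\le2^{-J}A+\sum_{l\ge1}2^{1-l}\Big(\frac{16K\sigma(3/2)^{l/2}w_l}{\sqrt n}+3\tau\Big)\le\frac{CK\sigma(w+\sqrt\gamma)}{\sqrt n}.$$
Finally, $|\Sigma^{1/2}(\hat\beta-\beta)|\le|m_0-\mu|$ because $\mu$ lies in the range of $\Sigma$. ∎

## References

Andoni, A. and I. Razenshteyn (2015) Optimal Data-Dependent Hashing for Approximate Near Neighbors. Proceedings of STOC.

Barvinok, A. (2002) Estimating $L^\infty$ Norms by $L^{2k}$ Norms for Functions on Orbits. Foundations of Computational Mathematics 2, 393–412.

Bhattiprolu, V., V. Guruswami and E. Lee (2017) Sum-of-Squares Certificates for Maxima of Random Tensors on the Sphere. Proceedings of APPROX/RANDOM.

Bickel, P.J., Y. Ritov and A.B. Tsybakov (2009) Simultaneous Analysis of Lasso and Dantzig Selector. The Annals of Statistics 37, 1705–1732.

Boucheron, S., G. Lugosi and P. Massart (2013) Concentration Inequalities. Oxford: Oxford University Press.

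Bunea, F., A.B. Tsybakov and M.H. Wegkamp (2007) Aggregation for Gaussian Regression. The Annals of Statistics 35, 1674–1697.

Candès, E.J. and Y. Plan (2011) Tight Oracle Inequalities for Low-Rank Matrix Recovery from a Minimal Number of Noisy Random Measurements. IEEE Transactions on Information Theory 57, 2342–2359.

Chandrasekaran, G., R. Meka and K. Stavropoulos (2025) Sparse Linear Regression is Easy on Random Supports. Preprint.

Charikar, M. (2002) Similarity Estimation Techniques from Rounding Algorithms. Proceedings of STOC.

Courtois, N., A. Klimov, J. Patarin and A. Shamir (2000) Efficient Algorithms for Solving Overdefined Systems of Multivariate Polynomial Equations. Proceedings of EUROCRYPT.

Donaldson, S.K. (2009) Some Numerical Results in Complex Differential Geometry. Pure and Applied Mathematics Quarterly 5, 571–618.

Forster, J. (2002) A Linear Lower Bound on the Unbounded Error Probabilistic Communication Complexity. Journal of Computer and System Sciences 65, 612–625.

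Garg, A., L. Gurvits, R. Oliveira and A. Wigderson (2020) Operator Scaling: Theory and Applications. Foundations of Computational Mathematics 20, 223–290.

Grötschel, M., L. Lovász and A. Schrijver (1988) Geometric Algorithms and Combinatorial Optimization. Berlin: Springer.

Gupte, A. and V. Vaikuntanathan (2021) The Fine-Grained Hardness of Sparse Linear Regression. Preprint.

Har-Peled, S., P. Indyk and S. Mahabadi (2018) Approximate Sparse Linear Regression. Proceedings of ICALP.

Horowitz, E. and S. Sahni (1974) Computing Partitions with Applications to the Knapsack Problem. Journal of the ACM 21, 277–292.

Impagliazzo, R. and R. Paturi (2001) On the Complexity of $k$-SAT. Journal of Computer and System Sciences 62, 367–375.

Kelner, J., F. Koehler, R. Meka and D. Rohatgi (2023) Feature Adaptation for Sparse Linear Regression. arXiv:2305.16892.

Kelner, J., F. Koehler, R. Meka and D. Rohatgi (2024) Lasso with Latents: Efficient Estimation, Covariate Rescaling, and Computational-Statistical Gaps. Proceedings of COLT.

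Koltchinskii, V., K. Lounici and A.B. Tsybakov (2011) Nuclear-Norm Penalization and Optimal Rates for Noisy Low-Rank Matrix Completion. The Annals of Statistics 39, 2302–2329.

Kunisky, D., A.S. Wein and A.S. Bandeira (2019) Notes on Computational Hardness of Hypothesis Testing: Predictions Using the Low-Degree Likelihood Ratio. Preprint.

Leiner, J., B. Duan, L. Wasserman and A. Ramdas (2025) Data Fission: Splitting a Single Data Point. Journal of the American Statistical Association 120, 135–146.

Lin, H., V. Mirrokni and D.P. Woodruff (2026) The Condition-Number Barrier in Sparse Least Squares. arXiv:2608.02588.

Nemirovski, A. (2000) Topics in Non-Parametric Statistics. Lecture Notes in Mathematics 1738. Berlin: Springer.

Raghavendra, P., S. Rao and T. Schramm (2017) Strongly Refuting Random CSPs Below the Spectral Threshold. Proceedings of STOC.

Raskutti, G., M.J. Wainwright and B. Yu (2011) Minimax Rates of Estimation for High-Dimensional Linear Regression over $\ell_q$-Balls. IEEE Transactions on Information Theory 57, 6976–6994.

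Tropp, J.A. (2015) An Introduction to Matrix Concentration Inequalities. Foundations and Trends in Machine Learning 8, 1–230.

Wein, A.S., A. El Alaoui and C. Moore (2019) The Kikuchi Hierarchy and Tensor PCA. Proceedings of FOCS.

Zhang, Y., M.J. Wainwright and M.I. Jordan (2014) Lower Bounds on the Performance of Polynomial-Time Algorithms for Sparse Linear Regression. Proceedings of COLT.
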